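# The F-signature function of an algebraic singularity has a second coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a $d$-dimensional local ring, essentially of finite type over an $F$-finite field of characteristic $p$. We prove that its normalized Frobenius splitting numbers equal $s(R)q^d+\beta(R)q^{d-1}+O(q^{d-2})$, where $q=p^e$. No grading, $\mathbb Q$-Gorenstein hypothesis or finite generation of the anticanonical algebra is assumed. The error term is optimal. The main new ingredient is that the symbolic powers of a divisorial ideal on a strongly $F$-regular affine variety are generated in linearly bounded degree.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be an $F$-finite Noetherian local ring of characteristic $p>0$ and dimension $d$. Write $q=p^e$ and $p^\alpha=[k:k^p]$. For a finitely generated module $M$, let $a_e(M)$ be the largest rank of a free direct summand of $F^e_*M$, and put
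$$b_e(M)=a_e(M)/q^{\alpha}.$$
The *$F$-signature* is $s(R)=\lim_e b_e(R)/q^d$. It originates in [SV] and [HL].

### Previous results

Aberbach and Enescu [AE2] proved that $s(R)$ exists if $R$ is $\mathbb N$-graded or $\mathbb Q$-Gorenstein on the punctured spectrum. Tucker [T] proved that it always exists. The best general asymptotic known is
$$b_e(R)=s(R)q^d+O(q^{d-1});\tag{1}$$
see [T] and Polstra–Tucker [PT].

For Hilbert–Kunz functions more is known. Huneke, McDermott and Monsky [HMM] showed that over an excellent normal local domain they have a *second coefficient*, that is, they have the form $e_{HK}q^d+\beta q^{d-1}+O(q^{d-2})$. Polstra and Tucker asked whether the same is true of $b_e(R)$ [PT, Section 7].

The answer is yes for the strongly $F$-regular rings treated in [AE2]. Their Condition (A) expresses $b_e(R)$ as a difference of two Hilbert–Kunz functions, so [HMM] applies. See [PT], and [CZ] for a recent account. Condition (A) is a uniform stabilization of colon ideals. The later work on such stabilization [AP, AHP] still assumes finiteness properties of the anticanonical algebra on the punctured spectrum. For general strongly $F$-regular rings, finite generation of this algebra is a conjecture [AHP, Conjecture 1.4].

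### New results

We obtain the second coefficient for every algebraic singularity.

**Theorem A.** *Let $R$ be a local ring of dimension $d$, essentially of finite type over an $F$-finite field. There is a real number $\beta(R)$ such that*
$$b_e(R)=s(R)q^d+\beta(R)q^{d-1}+O(q^{d-2}).$$

The substantial case is that of strongly $F$-regular rings, where we prove more. Let $K_R$ be a canonical divisor. For a torsion-free module $M$ of rank $r$, let $\det M\in\operatorname{Cl}(R)$ be the class of $(\bigwedge^rM)^{**}$.

**Theorem B.** *Suppose in addition that $R$ is strongly $F$-regular and $d\ge2$. There is a homomorphism $\theta:\operatorname{Cl}(R)\to\mathbb R$ such that every finitely generated torsion-free module $M$ of rank $r$ satisfies*
$$b_e(M)=r\,s(R)q^d+\Big(\theta(\det M)-\frac r2\,\theta(K_R)\Big)q^{d-1}+O(q^{d-2}).$$
*In particular, $\beta(R)=-\frac12\theta(K_R)$.*

The coefficient $\beta(R)$ can be nonzero, and in general there is no third coefficient (Section 7).

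The following theorem takes the place of finite generation of the anticanonical algebra. Degrees are measured with respect to any fixed finite set of algebra generators.

**Theorem C.** *Let $A$ be a strongly $F$-regular domain of finite type over an $F$-finite field, and let $J\subset A$ be an ideal of pure height one. There is a constant $C$ such that, for every $n\ge1$, the symbolic power $J^{(n)}$ is generated by elements of degree at most $Cn$.*

As a by-product, $F$-jumping numbers are discrete on every strongly $F$-regular variety (Corollary 7.3).

We do not prove Condition (A). Theorem A extends to every $F$-finite local ring whose completion is that of an algebraic singularity (Remark 6.1), but we do not settle the question for other complete local rings.

### Method

The proof of Theorem C uses the fact that $p^{-e}$-linear maps contract degrees. This idea is due to Anderson and was developed in [BMS, B]. We combine it with a factorization similar to the one behind Skoda's theorem for test ideals [HT]. A dimension count then bounds the Koszul homology of the Frobenius splitting ideals (Section 4). With that bound in hand, Section 5 adapts the class group argument of [HMM] and Kurano's use of the canonical class [Ku].

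## 2. Preliminaries

Modules are finitely generated, $\ell$ denotes length, and $e\ge1$. Implied constants never depend on $e$.

An additive map $\phi:M\to R$ is *$p^{-e}$-linear* if $\phi(r^qm)=r\phi(m)$. These maps are the elements of $\operatorname{Hom}_R(F^e_*M,R)$. An $F$-finite reduced ring $R$ is *strongly $F$-regular* if, for every $c$ outside the minimal primes, there are $e$ and a $p^{-e}$-linear map $\phi:R\to R$ with $\phi(c)=1$.

For $R$ local, set
$$I_e(M)=\{m\in M:\ \phi(m)\in\mathfrak m\text{ for all $p^{-e}$-linear }\phi:M\to R\},\qquad I_e=I_e(R).$$
Write $F^e_*M=R^{a}\oplus N$, where $N$ has no free summand. Then $F^e_*I_e(M)=\mathfrak m^{\oplus a}\oplus N$. Since $F^e_*$ multiplies lengths by $q^\alpha$,
$$b_e(M)=\ell(M/I_e(M)).$$
We have $\mathfrak m^{[q]}\subseteq I_e$. Every $R$-linear map $M\to M'$ sends $I_e(M)$ into $I_e(M')$. In particular, $I_eM\subseteq I_e(M)$, with equality if $M$ is free. Also
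$$b_e(F_*M)=p^\alpha b_{e+1}(M).\tag{2}$$

We use the following standard facts about $F$-finite rings.

* **(F1)** A strongly $F$-regular local ring is a normal domain, and the strongly $F$-regular locus is open [HH].
* **(F2)** For $R$ local and $P$ prime, $[k(P):k(P)^p]=p^{\alpha+\dim R/P}$ (Kunz; see [PT, Section 2]).
* **(F3)** If $R$ is normal, local and essentially of finite type over an $F$-finite field, duality for Frobenius gives an isomorphism of $F^e_*R$-modules $\operatorname{Hom}_R(F^e_*R,R)\cong F^e_*\big(R((1-q)K_R)\big)$; see [PT, Section 4].
* **(F4)** If $\mathfrak m$ has $\nu$ generators, then $\mathfrak m^{\nu q}\subseteq\mathfrak m^{[q]}$. Hence $\ell(T/\mathfrak m^{[q]}T)=O(q^{\dim T})$ for every module $T$.

**Lemma 2.1.** *If real numbers $c_e$ satisfy $c_{e+1}=p^nc_e+O(q^m)$ with $m<n$, then $c_e=\gamma q^n+O(q^m)$ for some $\gamma\in\mathbb R$.*

*Proof.* Consecutive terms of $c_e/q^n$ differ by $O(q^{m-n})$. Sum the geometric series. ∎

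## 3. Generation in linear degree

Let $A=\Bbbk[\xi_1,\dots,\xi_v]$ be a domain, finitely generated over an $F$-finite field $\Bbbk$. Let $A_{\le N}$ be the $\Bbbk$-span of the monomials in the $\xi_j$ of degree at most $N$. Let $\deg f$ be the least integer $N\ge0$ with $f\in A_{\le N}$. Then
$$\deg(fg)\le\deg f+\deg g,\qquad \deg(f+g)\le\max(\deg f,\deg g),$$
and $\dim_\Bbbk A_{\le N}=O(N^{\dim A})$.

**Lemma 3.1.**

1. *For each $e$ there is a finite set $U_e\subset A_{\le vq}$ such that every $g\in A$ can be written as $g=\sum_{u\in U_e}g_u^q\,u$ with $\deg g_u\le(\deg g)/q$.*
2. *Let $\psi:A\to A$ be $p^{-e_0}$-linear, and put $q_0=p^{e_0}$. There is a constant $C_\psi$ such that*
$$\deg\psi^m(g)\le q_0^{-m}\deg g+C_\psi\qquad\text{for all }g\in A,\ m\ge1.$$

*Proof.* (1) Take for $U_e$ the elements $\lambda\xi_1^{i_1}\cdots\xi_v^{i_v}$, where $0\le i_j<q$ and $\lambda$ runs through a basis of $\Bbbk$ over $\Bbbk^q$.

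(2) Let $C_0$ be the largest degree of an element of $\psi(U_{e_0})$. By (1), $\psi(g)=\sum g_u\psi(u)$ has degree at most $(\deg g)/q_0+C_0$. Iterate, and take $C_\psi=2C_0$. ∎

**Proof of Theorem C.** The ring $A$ is normal. Thus $J^{(n)}$ is the intersection of the ideals $J^nA_P$ over all height one primes $P$. Every $p^{-e}$-linear map $\phi:A\to A$ satisfies
$$\phi\big(J^{(nq)}\big)\subseteq J^{(n)}.\tag{3}$$
Indeed, $\phi$ extends to each $A_P$, and if $JA_P=hA_P$ then $\phi(h^{nq}A_P)\subseteq h^nA_P$.

Fix $0\ne z\in J$. By strong $F$-regularity there is a $p^{-e_0}$-linear map $\psi$ with $\psi(z)=1$. Put $q_0=p^{e_0}$ and $\sigma_m=1+q_0+\dots+q_0^{m-1}$, with $\sigma_0=0$. Since $\sigma_m=1+q_0\sigma_{m-1}$, we have $\psi(z^{\sigma_m})=z^{\sigma_{m-1}}$. Therefore $\psi^m(z^{\sigma_m})=1$. Set
$$B=v+\deg z+C_\psi,\qquad C=2q_0B.$$
These constants do not depend on $n$.

Given $n\ge1$, choose $m$ with $\sigma:=\sigma_m\ge n$. Put $Q=q_0^m$, $\phi=\psi^m$ and $\kappa=\lfloor\sigma/n\rfloor$. Then
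$$n\kappa\le\sigma\le Q,\qquad \kappa\ge\frac{\sigma}{2n}\ge\frac{Q}{2nq_0}.\tag{4}$$

Let $f\in J^{(n)}$. Apply Lemma 3.1(1) to $f^\kappa$, obtaining $f^\kappa=\sum_u g_u^Q\,u$ with $\deg u\le vQ$. Since $\phi(z^\sigma)=1$,
$$f=\phi\big(f^\kappa\cdot f^{Q-\kappa}z^\sigma\big)=\sum_u g_uf_u,\qquad\text{where } f_u=\phi\big(u\,f^{Q-\kappa}z^\sigma\big).$$
By (4), $f^{Q-\kappa}z^\sigma\in J^{(nQ-n\kappa+\sigma)}\subseteq J^{(nQ)}$. Hence $f_u\in J^{(n)}$ by (3). By Lemma 3.1(2) and (4),
$$\deg f_u\le\frac{vQ+(Q-\kappa)\deg f+\sigma\deg z}{Q}+C_\psi\le\Big(1-\frac1{2nq_0}\Big)\deg f+B.$$

If $\deg f>Cn$, the right side is less than $\deg f$. So every element of $J^{(n)}$ of degree greater than $Cn$ is an $A$-linear combination of elements of $J^{(n)}$ of smaller degree. Induction on the degree finishes the proof. ∎

## 4. An estimate in codimension two

Throughout Sections 4 and 5, $R$ is as in Theorem B.

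We may write $R=A_{\mathfrak n}$, where $A$ is as in Theorem C and $\mathfrak n$ is a maximal ideal. To see this, lift a transcendence basis of $k$ over the ground field to $R$. Adjoining the lifts to the ground field gives an $F$-finite field $\Bbbk\subset R$ over which $k$ is finite. Then $R$ is the localization of a finitely generated $\Bbbk$-subalgebra $A$ at a maximal ideal. By (F1), we may invert one element so that $A$ is strongly $F$-regular. Note that $\dim A=d$.

Call $x,y\in\mathfrak m$ a *pair* if $(x,y)R$ has height two. A pair is a regular sequence on every nonzero reflexive ideal $M$, including $M=R$. Indeed, suppose $f\in M$ and $yf\in xM$. At each height one prime $P$, either $x$ or $y$ is a unit, so $f/x\in M_P$. Hence $f/x\in M$.

**Proposition 4.1.** *Let $\mathfrak j\subset R$ be an ideal of pure height one, and let $x,y$ be a pair. There is a constant $C'$ such that*
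$$\ell\Big(\mathfrak j^{(n)}\big/\big((x,y)+\mathfrak m^N\big)\mathfrak j^{(n)}\Big)\le C'N^{d-2}\qquad\text{for all }1\le n\le N.$$

*Proof.* After multiplying by units we may assume $x,y\in A$. Put $J=\mathfrak j\cap A$ and $M=\mathfrak j^{(n)}=J^{(n)}R$. Let $V$ be the quotient in the statement.

For each $j$ there is a monic polynomial $h_j$ over $\Bbbk$ with $h_j(\xi_j)\in\mathfrak n$. Since $h_j(\xi_j)^N\in\mathfrak n^N$, the ring $R/\mathfrak m^N=A/\mathfrak n^N$ is spanned over $\Bbbk$ by $A_{\le C_1N}$, where $C_1$ is the sum of the degrees of the $h_j$. By Theorem C, $V$ is therefore spanned by the image of $J^{(n)}\cap A_{\le(C+C_1)N}$. Choose $f_1,\dots,f_L$ in this space whose images form a $\Bbbk$-basis of $V$.

We claim that the $N^2L$ elements
$$x^iy^jf_l\qquad(0\le i,j<N,\ \ 1\le l\le L)$$
are linearly independent over $\Bbbk$. Suppose that $\sum\lambda_{ijl}x^iy^jf_l=0$ is a nontrivial relation. Let $t$ be the least value of $i+j$ for which some $\lambda_{ijl}$ is nonzero. Since $x,y$ is $M$-regular, Rees's theorem [M, Theorem 16.2] gives
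$$\operatorname{gr}_{(x,y)}M\cong\big(M/(x,y)M\big)[X,Y].$$
Reading the relation in degree $t$, we get $\sum_l\lambda_{ijl}f_l\in(x,y)M$ whenever $i+j=t$. These sums vanish in $V$, so all their coefficients are zero. This contradiction proves the claim.

All these elements lie in $A_{\le C_2N}$, where $C_2=C+C_1+\deg x+\deg y$. Hence
$$N^2L\le\dim_\Bbbk A_{\le C_2N}=O(N^d).$$
Since $\ell(V)\le L$, the proposition follows. ∎

In particular, $\mathfrak j^{(n)}$ needs only $O(n^{d-2})$ generators. For polynomial bounds on the number of generators of more general symbolic powers, see [S].

**Proposition 4.2.** *For every pair $x,y$, we have $\ell\big(0:_{R/I_e}(x,y)\big)=O(q^{d-2})$.*

*Proof.* Choose $K_R$ effective and nonzero, and put $\mathfrak j=R(-K_R)$. Let $W$ be the set of $p^{-e}$-linear maps $R\to R$, with the module structure $(r\phi)(c)=\phi(rc)$. By (F3), $W\cong\mathfrak j^{(q-1)}$. Put
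$$\overline W=W\big/\big((x,y)+\mathfrak m^{[q]}\big)W,\qquad Z=0:_{R/I_e}(x,y).$$
Proposition 4.1, with $n=q-1$ and $N=\nu q$ as in (F4), gives $\ell(\overline W)=O(q^{d-2})$.

Let $c\in R$ represent an element of $Z$. For every $\phi\in W$, the values $\phi(xc)$ and $\phi(yc)$ lie in $\mathfrak m$. So does $\phi(r^qc)=r\phi(c)$ for $r\in\mathfrak m$. Evaluation therefore defines a map of $k$-vector spaces
$$F^e_*Z\longrightarrow\operatorname{Hom}_k\big(F^e_*\overline W,k\big),\qquad c\longmapsto\big(\phi\mapsto\phi(c)\bmod\mathfrak m\big).$$
It is injective by the definition of $I_e$. Comparing dimensions gives $q^\alpha\ell(Z)\le q^\alpha\ell(\overline W)$. ∎

## 5. Proof of Theorem B

Write $u_e\approx u'_e$ if $u_e-u'_e=O(q^{d-2})$. Call a module *small* if it is zero or has dimension at most $d-2$. Equivalently, it vanishes at all primes of height at most one. By prime avoidance, this is also equivalent to being killed by a pair. Define sequences indexed by $e$:
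$$\operatorname{tor}_i(M)=\ell\big(\operatorname{Tor}^R_i(M,R/I_e)\big),\qquad h_e(M)=\ell(M/I_eM).$$
Note that $h_e(R)=b_e(R)$.

**Lemma 5.1.**

1. *If $T$ is small, then $\operatorname{tor}_i(T)\approx0$ for every $i\ge0$.*
2. *If $M$ is torsion-free, then $\operatorname{tor}_1(M)\approx0$.*
3. *If $M$ is torsion-free, then $b_e(M)\approx h_e(M)$.*

*Proof.* (1) The case $i=0$ follows from (F4).

Suppose $T=R/(x,y)$ for a pair $x,y$. The Koszul complex resolves $T$, so $\operatorname{tor}_i(T)=0$ for $i>2$. Proposition 4.2 says that $\operatorname{tor}_2(T)\approx0$. The Koszul complex of $x,y$ on the finite length module $R/I_e$ has Euler characteristic zero. Hence $\operatorname{tor}_1(T)=\operatorname{tor}_0(T)+\operatorname{tor}_2(T)\approx0$.

For general small $T$, choose a pair $x,y$ killing $T$ and an exact sequence
$$0\to T'\to(R/(x,y))^r\to T\to0.$$
Then $T'$ is small, and $\operatorname{tor}_i(T)\le r\operatorname{tor}_i(R/(x,y))+\operatorname{tor}_{i-1}(T')$. Conclude by induction on $i$.

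(2) Choose an exact sequence $0\to\Omega\to G\to M\to0$ with $G$ free. Since $R$ is normal, $M$ is free in codimension one. So $\operatorname{Ext}^1_R(M,\Omega)$ is small, and some pair $x,y$ kills it. Multiplication by $x$ and by $y$ on $M$ then factor through $G$. Thus $x$ and $y$ kill $\operatorname{Tor}_i(M,-)$ for all $i\ge1$.

Put $\overline M=M/xM$. The sequence $0\to M\xrightarrow{x}M\to\overline M\to0$ gives an exact sequence
$$0\to\operatorname{Tor}_2(M,R/I_e)\to\operatorname{Tor}_2(\overline M,R/I_e)\to\operatorname{Tor}_1(M,R/I_e)\to0.$$
Hence $\operatorname{tor}_1(M)\le\operatorname{tor}_2(\overline M)$, and $y^2$ kills the middle term.

The kernel $T'$ and cokernel $T''$ of multiplication by $y^2$ on $\overline M$ are small. This multiplication induces the zero composite
$$\operatorname{Tor}_2(\overline M,R/I_e)\to\operatorname{Tor}_2(y^2\overline M,R/I_e)\to\operatorname{Tor}_2(\overline M,R/I_e).$$
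The kernels of the two maps have lengths at most $\operatorname{tor}_2(T')$ and $\operatorname{tor}_3(T'')$, respectively. By (1),
$$\operatorname{tor}_2(\overline M)\le\operatorname{tor}_2(T')+\operatorname{tor}_3(T'')\approx0.$$

(3) Dualizing a surjection $R^n\to M^*$ gives inclusions $M\subseteq M^{**}\subseteq R^n$. Here $M^{**}/M$ is small and $R^n/M^{**}$ is torsion-free. By (1) and (2), $\operatorname{tor}_1(R^n/M)\approx0$. So the kernel $(M\cap I_eR^n)/I_eM$ of the map $M/I_eM\to R^n/I_eR^n$ has length $O(q^{d-2})$. The claim follows from the inclusions
$$I_eM\subseteq I_e(M)\subseteq M\cap I_eR^n.\qquad∎$$

Parts (1) and (2) have the following consequence.

> $(*)$ If $0\to M'\to M\to M''\to0$ is exact and $M''$ is small or torsion-free, then $h_e(M)\approx h_e(M')+h_e(M'')$. If $M''$ is small, the last term can be omitted.

For a Weil divisor $D$, put $\delta_e(D)=h_e(R(D))-h_e(R)$. This depends only on the class of $D$.

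**Lemma 5.2.**

1. *For all divisors $D$ and $D'$, $\delta_e(D+D')\approx\delta_e(D)+\delta_e(D')$.*
2. *If $M$ is torsion-free of rank $r$, then $b_e(M)\approx r\,b_e(R)+\delta_e(\det M)$.*

*Proof.* (1) Every divisor class contains an effective divisor avoiding any given finite set of height one primes. This is because the semilocalization of $R$ at those primes is a principal ideal domain. So we may assume $D=-E$ and $D'=-E'$, where $E$ and $E'$ are effective and have no common component.

Put $\mathfrak b=R(-E)+R(-E')$. Then $R/\mathfrak b$ is small, so $h_e(\mathfrak b)\approx h_e(R)$. Now apply $(*)$ to
$$0\to R(-E-E')\to R(-E)\oplus R(-E')\to\mathfrak b\to0.$$

(2) Filter $M$ with torsion-free rank one quotients $L_1,\dots,L_r$, and write $L_i^{**}\cong R(D_i)$. Then $\det M=\sum D_i$ in $\operatorname{Cl}(R)$, and each $L_i^{**}/L_i$ is small. By $(*)$, $h_e(M)\approx\sum h_e(R(D_i))$. Apply (1) and Lemma 5.1(3). ∎

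Put $\rho=p^{d+\alpha-1}$ and $\Lambda=\det F_*R$.

**Lemma 5.3.** *In $\operatorname{Cl}(R)$ we have $\det F_*(R(D))=\Lambda+\rho D$ and $2\Lambda=\rho(p-1)K_R$.*

*Proof.* For an inclusion $M'\subseteq M$ of torsion-free modules of equal rank,
$$\det M'=\det M-\sum_{\operatorname{ht}P=1}\ell_{R_P}\big((M/M')_P\big)\,[P].$$
We may assume $D=-E$ with $E$ effective. By (F2), the quotient $F_*R/F_*(R(-E))$ has length $\rho\operatorname{ord}_P(E)$ at each height one prime $P$. This proves the first formula.

Taking determinants in (F3) with $e=1$ now gives $-\Lambda=\Lambda+\rho(1-p)K_R$, which is the second formula. ∎

**Proof of Theorem B.** By (F2), the module $F_*(R(D))$ has rank $p^{d+\alpha}$. Equation (2) and Lemmas 5.2 and 5.3 give
$$p^\alpha b_{e+1}(R(D))\approx p^{d+\alpha}b_e(R)+\delta_e(\Lambda)+\rho\,\delta_e(D).\tag{5}$$
Subtract the case $D=0$ and divide by $p^\alpha$. Using Lemma 5.1(3), we get
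$$\delta_{e+1}(D)\approx p^{d-1}\delta_e(D).$$
By Lemma 2.1 there is a real number $\theta(D)$ with $\delta_e(D)\approx\theta(D)q^{d-1}$. By Lemma 5.2(1), $\theta$ is a homomorphism on $\operatorname{Cl}(R)$. Lemma 5.3 then gives $\theta(\Lambda)=\frac12\rho(p-1)\theta(K_R)$.

The case $D=0$ of (5) now reads
$$b_{e+1}(R)\approx p^db_e(R)+\tfrac12\big(p^d-p^{d-1}\big)\theta(K_R)\,q^{d-1}.$$
Thus the sequence $c_e=b_e(R)+\frac12\theta(K_R)q^{d-1}$ satisfies $c_{e+1}\approx p^dc_e$. By Lemma 2.1, $c_e\approx\gamma q^d$ for some $\gamma$. Dividing by $q^d$ shows that $\gamma=s(R)$. Therefore
$$b_e(R)\approx s(R)q^d-\tfrac12\theta(K_R)q^{d-1}.$$
The formula for general $M$ follows from Lemma 5.2(2). ∎

## 6. Proof of Theorem A

If $R$ is strongly $F$-regular and $d\ge2$, apply Theorem B. If $R$ is strongly $F$-regular and $d\le1$, then $R$ is regular and $b_e(R)=q^d$. If the Frobenius map of $R$ does not split, then $b_e(R)=0$ for all $e\ge1$.

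Suppose that $R$ is $F$-split, hence reduced, but not strongly $F$-regular. This case follows from the methods of [PT]. We include the argument.

Let $\mathcal P=\bigcap_eI_e$ be the splitting prime of [AE1]. It is a prime ideal, and every $p^{-e}$-linear map $R\to R$ preserves it. Since $R$ is not strongly $F$-regular, $\mathcal P$ contains an element outside all minimal primes. So the domain $S=R/\mathcal P$ has dimension $n\le d-1$. Moreover $b_e(R)=\ell(S/I_eS)$.

It suffices to prove
$$b_e(R)=\gamma q^n+O(q^{n-1})\quad\text{for some }\gamma\in\mathbb R.\tag{6}$$
Indeed, Theorem A then holds with $s(R)=0$, where $\beta(R)=\gamma$ if $n=d-1$ and $\beta(R)=0$ otherwise.

If $n=0$, then $I_e=\mathfrak m$ and $b_e(R)=1$. Assume $n\ge1$. Let $\psi:R\to R$ be $p^{-1}$-linear with $\psi(1)=1$. It induces a nonzero $p^{-1}$-linear map on $S$. The definition of $I_e$ gives
$$I_e^{[p]}\subseteq I_{e+1},\qquad\psi(I_{e+1})\subseteq I_e.\tag{7}$$

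By (F2), $F_*S$ has rank $r=p^{n+\alpha}$. Choose $c_1,\dots,c_r\in S$ forming a basis of $\operatorname{Frac}S$ over its subfield of $p$-th powers. Consider the $S$-linear maps
$$S^r\to F_*S,\quad(g_i)_i\mapsto\sum_i g_i^pc_i,\qquad\text{and}\qquad F_*S\to S^r,\quad g\mapsto\big(\psi(c_ig)\big)_i.$$
Both are injective, the second because $\psi$ is nonzero on $\operatorname{Frac}S$. So both have torsion cokernel.

By (7), they induce maps in both directions between $(S/I_eS)^r$ and $F_*(S/I_{e+1}S)$. These two modules are killed by $\mathfrak m^{[q]}$. By (F4), the induced maps therefore have cokernels of length $O(q^{n-1})$. It follows that
$$p^\alpha b_{e+1}(R)=p^{n+\alpha}b_e(R)+O(q^{n-1}).$$
Lemma 2.1 gives (6). ∎

**Remark 6.1.** The numbers $b_e(R)$ do not change under completion. So Theorem A holds for every $F$-finite local ring whose completion is isomorphic to the completion of a ring as in the theorem.

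## 7. Examples and an application

In the two examples, $k$ is perfect and the rings are localized at the origin. Both are standard toric computations.

**Example 7.1 (the second coefficient can be nonzero).** Give $k[x_1,x_2,y_1,y_2,y_3]$ the weights $w(x_i)=1$ and $w(y_j)=-1$. Let $M_j$ be the part of weight $j$, and let $R=M_0$. Then $d=4$.

The module $F^e_*R$ is the direct sum of the rank one modules $M_{-w(\mu)/q}$. Here $\mu$ runs over the monomials with all exponents less than $q$ and with $q\mid w(\mu)$. Such a summand is free exactly when $w(\mu)=0$. Counting these monomials gives
$$b_e(R)=\binom{2q+2}{4}-5\binom{q+2}{4}=\frac{11q^4+6q^3+q^2+6q}{24}.$$
So $\beta(R)=1/4$.

**Example 7.2 (the error term is optimal).** Let $p\equiv2\pmod3$ and $d\ge2$, and let
$$R=k[x^3,x^2y,xy^2,y^3,z_1,\dots,z_{d-2}].$$
Then $b_e(R)$ is $q^{d-2}$ times the number of $(i,j)$ with $0\le i,j<q$ and $3\mid i+j$. Thus
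$$b_e(R)=\tfrac13q^d+\epsilon_eq^{d-2},$$
where $\epsilon_e=2/3$ for even $e$ and $\epsilon_e=-1/3$ for odd $e$. So a third coefficient can fail to exist in every dimension $d\ge2$.

Finally, let $A$ be as in Theorem C, and let $\mathfrak a\ne0$ be an ideal. Since $A$ is strongly $F$-regular, the test ideals of $\mathfrak a$ are given by
$$\tau(\mathfrak a^t)=\sum_{e\ge1}\sum_\phi\phi\big(\mathfrak a^{\lceil tq\rceil}\big),$$
where $\phi$ runs over the $p^{-e}$-linear maps $A\to A$ [HT]. They decrease as $t$ grows. The values of $t$ where they change are the *$F$-jumping numbers*. These were known to be discrete when the anticanonical algebra is finitely generated [KSSZ], or is so away from finitely many points [GS].

**Corollary 7.3.** *For $A$ as in Theorem C, the $F$-jumping numbers of every nonzero ideal have no accumulation point.*

*Proof.* Fix a nonzero $p^{-1}$-linear map $\psi:A\to A$, with associated effective divisor $D$. Put $\sigma=(q-1)/(p-1)$. The divisor of $\psi^e$ is $\sigma D$. So the $p^{-e}$-linear maps $A\to A$ are exactly the maps $g\mapsto\psi^e(hg)$ with $h\in A(\sigma D)$. (Both statements are standard and are checked at height one primes.)

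Choose $0\ne w\in A(-D)$, and put $J=wA(D)\subseteq A$. Then $A(\sigma D)=w^{-\sigma}J^{(\sigma)}$. By Theorem C, or trivially if $J=A$, the ideal $J^{(\sigma)}$ has generators $f$ of degree at most $Cq$.

Fix generators of $\mathfrak a$. The ideal $w\,\tau(\mathfrak a^t)$ is generated by the elements
$$w\,\psi^e\big(w^{-\sigma}fug\big)=\psi^e\big(w^{q-\sigma}fug\big).$$
Here $e\ge1$, $f$ is as above, $u\in U_e$, and $g$ is a product of $\lceil tq\rceil$ generators of $\mathfrak a$. By Lemma 3.1(2), these elements have degree at most $C''(1+t)$, with $C''$ independent of $e$ and $t$.

We conclude as in [BMS, B]. For $t\le t_0$, the ideals $w\,\tau(\mathfrak a^t)$ form a chain. Each is generated by its intersection with one fixed finite-dimensional $\Bbbk$-vector space. So only finitely many of them are distinct. ∎
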